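# A Littlewood–Richardson rule for K-theoretic Schur Q-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lewis and Marberg proved that the symmetric part of their multipeak algebra is spanned by the functions $GQ_\lambda$, and that the skew versions of these functions are symmetric. We determine the multiplication table of this algebra by a positive tableau rule for every product $GQ_\lambda GQ_\mu$. Equivalently, we give a Littlewood–Richardson rule for the $K$-theory of the Lagrangian Grassmannian. We deduce a strengthened form of an inequality conjectured by Pechenik and Yong, and a positive expansion that refines the symmetry theorem.

## 1. Introduction

### 1.1 Known results

Throughout, $\kappa,\lambda,\mu,\nu$ are strict partitions. Row $i$ of the shifted diagram of $\lambda$ occupies columns $i,\dots,i+\lambda_i-1$. As in [LM],
$$GQ_{\mu/\kappa}=\sum_T\beta^{|T|-|\mu/\kappa|}x^T,$$
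summed over semistandard shifted set-valued tableaux of shape $\mu/\kappa$. Forbidding primed entries on the diagonal gives $GP_{\mu/\kappa}$. For $\kappa=\emptyset$ these are the functions of Ikeda and Naruse [IN].

Lewis and Marberg proved that the skew functions are symmetric [LM, Thm. 5.5]. They also proved that the $GQ_\lambda$ are a pseudobasis for the algebra of symmetric multipeak functions [LM, Thm. 5.11]. Define integers $q^\nu_{\lambda\mu}$ and $p^\nu_{\lambda\mu}$ by
$$GQ_\lambda GQ_\mu=\sum_\nu q_{\lambda\mu}^\nu\,\beta^{|\nu|-|\lambda|-|\mu|}GQ_\nu,\qquad GP_\lambda GP_\mu=\sum_\nu p_{\lambda\mu}^\nu\,\beta^{|\nu|-|\lambda|-|\mu|}GP_\nu .$$
Up to sign, these are the $K$-theoretic Schubert structure constants of the Lagrangian and the maximal orthogonal Grassmannians [IN].

A positive rule for $p^\nu_{\lambda\mu}$ is due to Clifford, Thomas and Yong [CTY]; see also [BS, PY]. For $q^\nu_{\lambda\mu}$, the best previous results known to us are these.

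- When $|\nu|=|\lambda|+|\mu|$, the classical shifted Littlewood–Richardson rule applies [St].
- The numbers are nonnegative, by a geometric theorem of Brion [Br].
- Only finitely many $\nu$ occur, by later work of Lewis and Marberg [LM2].
- Buch and Ravikumar [BR] gave a positive rule when $\mu$ has one row.
- When $\mu$ is a trapezoid $(a,a-2,a-4,\dots)$, Arroyo, Hamaker, Hawkes and Pan [AHHP] showed that the product is a type C $K$-Stanley function, and conjectured a rule for it.
- Marberg [Ma] gave a positive recursion for $K$-Stanley functions. It covers trapezoids and shows that $GQ_{\mu/\kappa}$ is $GQ$-positive.

Finding a combinatorial rule for general $q^\nu_{\lambda\mu}$ is stated as an open problem in [PY], [AHHP] and [Ma]. We solve this problem.

### 1.2 The rule

A **state** is an involution $\gamma$ of $\mathbb Z$ whose fixed points are coloured $0$ or $1$. We draw its 2-cycles as arcs. Its **support**, required to be finite, consists of the arc ends and the points of colour $1$. A state without arcs is a **colouring** $\delta:\mathbb Z\to\{0,1\}$. The zero colouring is denoted $\mathbf 0$.

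For $t\in\mathbb Z$, define the state $\gamma\circ t$ as follows.

- **Join.** If $t$ and $t+1$ are fixed points of the same colour, join them by an arc.
- **Swap.** If they are not both fixed and $\gamma(t)<\gamma(t+1)$, exchange them. An arc end carries its arc with it, and a fixed point carries its colour.
- Otherwise, do nothing.

An **increasing tableau** of shifted shape $\nu/\lambda$ is a filling by integers that increases strictly along rows and down columns. We write $\gamma\circ T$ for the result of applying the entries of $T$ to $\gamma$, reading rows from bottom to top and each row from left to right.

A pair $(\delta,T)$, consisting of a colouring and an increasing tableau, is **admissible** if $\delta(t+1)=0$ for every entry $t$ of $T$ on the main diagonal.

Finally, let $m=\ell(\mu)$. Let $\gamma_\mu$ be the state with the pairwise crossing arcs
$$(1,m+\mu_m),\ (2,m+\mu_{m-1}),\ \dots,\ (m,m+\mu_1),$$
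and with all fixed points of colour $0$.

**Theorem A.** *For all $\lambda,\mu,\nu$, the coefficient $q_{\lambda\mu}^\nu$ is the number of admissible pairs $(\delta,T)$ such that $T$ has shape $\nu/\lambda$ and $\delta\circ T=\gamma_\mu$.*

By Lemma 1 below, every such $\delta$ is supported in $[1,m+\mu_1]$, and every such $T$ has entries in $[0,m+\mu_1]$. So Theorem A contains both the positivity and the finiteness theorems above.

**Example.** Let $\lambda=\mu=(2,1)$, so that $\gamma_\mu$ has arcs $(1,3)$ and $(2,4)$. A contributing colouring has the form $c,c,d,d$ on positions $1,2,3,4$. The table lists all contributing pairs, with the rows of $T$ written from top to bottom.

| $T$ | $\nu$ | allowed $(c,d)$ |
|---|---|---|
| 12 / 3 | 42 | all four |
| 12 / 23 | 43 | $c\ne d$ |
| 12 / 3 / 4 | 421 | $d=1$ |
| 012 / 3 | 52 | $c=1$ |
| 12 / 23 / 4 | 431 | $(0,1)$ |
| 012 / 23 | 53 | $(1,0)$ |
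| 012 / 3 / 4 | 521 | $(1,1)$ |

Hence
$$GQ_{21}^2=4GQ_{42}+2\beta(GQ_{43}+GQ_{421}+GQ_{52})+\beta^2(GQ_{431}+GQ_{53}+GQ_{521}).$$

### 1.3 Consequences

Pechenik and Yong conjectured that $p^\nu_{\lambda\mu}\le q^\nu_{\lambda\mu}$ [PY, Conj. 8.3]. We prove more.

**Theorem B.** *The pairs in Theorem A with $\delta=\mathbf 0$ are counted by $p^\nu_{\lambda\mu}$. If $p^\nu_{\lambda\mu}\neq0$, then $\ell(\nu)\le\ell(\lambda)+\ell(\mu)$ and*
$$q^\nu_{\lambda\mu}\ \ge\ 2^{\ell(\lambda)+\ell(\mu)-\ell(\nu)}\,p^\nu_{\lambda\mu}.$$

The constant is sharp, since equality holds when $|\nu|=|\lambda|+|\mu|$.

For $\kappa\subseteq\mu$, put
$$GQ_{\mu/\!/\kappa}=\sum_{\kappa'}\beta^{|\kappa|-|\kappa'|}GQ_{\mu/\kappa'},$$
where $\kappa'$ is obtained from $\kappa$ by deleting any set of removable boxes [LM, Prop. 5.6]. Define $GP_{\mu/\!/\kappa}$ in the same way. These relations are unitriangular, so the symmetry theorem of [LM] is equivalent to the symmetry of these functions. We expand them explicitly in the stable Grothendieck polynomials $G_\alpha$.

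**Theorem C.** *We have*
$$GQ_{\mu/\!/\kappa}=\sum_{(\delta,T,P)}\beta^{|\mathrm{sh}(P)|+|\kappa|-|\mu|}\,G_{\mathrm{sh}(P)}.$$
*The sum is over admissible pairs $(\delta,T)$ of shape $\kappa$ and increasing tableaux $P$ of ordinary partition shape such that $\delta\circ T\circ P=\gamma_\mu$. The terms with $\delta=\mathbf 0$ sum to $GP_{\mu/\!/\kappa}$.*

We do not address the conjecture of [AHHP] on a tableau rule for the $GQ$-expansion of the skew functions.

**Origins of the method.** Up to a change of sign convention, our states are clans and $\circ$ is the Richardson–Springer monoid action [RS]. Words acting on involutions and on clans have been related to shifted tableaux in [HMP] and [BP]. Section 4 is a cancellation argument in the spirit of [FG]. Section 5 is an algebraic, coloured form of a $K$-theoretic jeu de taquin slide [TY].

All the functions above are homogeneous when $\deg\beta=-1$. **From now on we set $\beta=1$.**

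## 2. The action on states

**Lemma 1.**

(a) *The action satisfies $tt=t$, $\ st=ts$ for $|s-t|\ge2$, and $t(t+1)t=(t+1)t(t+1)$.*

(b) *The support of $\gamma\circ t$ contains $t$ or $t+1$. If it lies in an interval, then so does the support of $\gamma$.*

*Proof.* (a) After a join or swap at $t$ we have $\gamma(t)>\gamma(t+1)$, so a second $t$ does nothing.

Let $|s-t|\ge2$. A move at one of these letters can change which case applies at the other only if two arcs connect $\{s,s+1\}$ to $\{t,t+1\}$. In that case either letter makes the two arcs nested, and neither letter changes a nested pair. So $s$ and $t$ commute.

For the braid relation, call a point of $\{t,t+1,t+2\}$ *inner* if $\gamma$ maps it into this set.

- If at most one point is inner, both words sort the three points into decreasing order of their $\gamma$-values.
- Suppose exactly two points are inner. Both words move the third point to the left end if its value is large, and to the right end if it is small. Both act on the inner pair as one letter would if the pair were adjacent.
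- Suppose all three are inner. The colour patterns $010$ and $101$ are fixed by both letters. Both words send every other configuration to the arc $(t,t+2)$ over a fixed point, whose colour is the sum modulo $2$ of the original colours.

(b) The first claim is immediate from the definition. A join removes no point from the support, and a swap of two arc ends preserves it. Any other swap moves an arc end outward over a fixed point. So the convex hull of the support never shrinks. ∎

Fix $N\ge2$, and let $V$ be the free abelian group on the states supported in $[2,N]$. All other states are set equal to zero in $V$. By Lemma 1, the rule $\gamma u_t=\gamma\circ t$ defines right operators $u_1,\dots,u_N$ on $V$ satisfying the relations in (a).

Any state can be translated into $[2,N]$ for large $N$. By (b), every colouring and word that produce it then have support in $[2,N]$ and letters in $[1,N]$. So we lose nothing by working in $V$.

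Put
$$A_t(y)=(1+yu_t)(1+yu_{t+1})\cdots(1+yu_N),\qquad A(y)=A_1(y),\qquad O_t(y)=u_tA_{t+1}(y),$$
with $A_{N+1}=1$. We use the standard consequence of the relations in (a), due to Fomin and Kirillov [FK], that
$$A_t(x)A_t(y)=A_t(y)A_t(x).\tag{1}$$

Let $B\in V$ be the sum of all colourings supported in $[1,N+1]$. Those with $\delta(1)=1$ or $\delta(N+1)=1$ vanish in $V$. Let $B[\,\cdots]$ be the sum of the terms of $B$ that satisfy the conditions in the brackets.

For $\varepsilon\in\{0,1\}$, define
$$R_n^\varepsilon(y_1,\dots,y_n)=\sum_{t_1,\dots,t_n}B[\delta(t_j+1)=\varepsilon\text{ for all }j]\;O_{t_n}(y_n)\cdots O_{t_1}(y_1).\tag{2}$$
The sum is over sequences in $[1,N]$ with $t_{j+1}\ge t_j+2$. Thus $R_0^\varepsilon=B$, and $R_n^\varepsilon=0$ for large $n$. We write $R_n=R_n^0$.

## 3. Symmetrization

A symmetric function will mean a sequence of symmetric polynomials in $x_1,\dots,x_M$, for $M\ge0$, that is compatible with setting $x_M=0$. Write $x\oplus y=x+y+xy$.

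Let $g(z;x)$ be such a sequence with coefficients in $\mathbb Z[z]$. Define
$$\varphi(g)(x_1,\dots,x_M)=\sum_{i=1}^M(x_i\oplus x_i)\prod_{j\ne i}\frac{(x_i\oplus x_j)(1+x_j)}{x_i-x_j}\;g(x_i;x_1,\dots,\widehat{x_i},\dots,x_M).$$
Multiplying by the Vandermonde product gives an antisymmetric polynomial, so $\varphi(g)$ is a symmetric polynomial. It is also compatible with setting $x_M=0$. For any symmetric function $h$, the definition gives
$$h\cdot\varphi(g)=\varphi\big(h(z,x)\,g\big).\tag{3}$$

Define linear maps $\langle\,\cdot\,\rangle_n$ on $\mathbb Z[y_1,\dots,y_n]$ by $\langle1\rangle_0=1$ and
$$\langle y_1^af(y_2,\dots,y_n)\rangle_n=\varphi\big(z^a\langle f\rangle_{n-1}\big).$$
In $M\ge n$ variables, this unwinds to
$$\langle f\rangle_n=\frac1{(M-n)!}\sum_{w\in S_M}w\Bigg(f(x_1,\dots,x_n)\prod_{i=1}^n(x_i\oplus x_i)\prod_{j=i+1}^M\frac{(x_i\oplus x_j)(1+x_j)}{x_i-x_j}\Bigg).\tag{4}$$

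Write $y^{\lambda-1}=\prod_{i\le\ell(\lambda)}y_i^{\lambda_i-1}$. Ikeda and Naruse [IN, Def. 2.1 and Thm. 9.1] proved that
$$GQ_\lambda=\langle y^{\lambda-1}\rangle_{\ell(\lambda)}.\tag{5}$$
They also proved that replacing $x_i\oplus x_i$ by $x_i$ in this formula gives $GP_\lambda$.

Put $Y_n=(1+y_1)\cdots(1+y_n)$. The tableau definition gives $1+GQ_1=\prod_i(1+x_i)^2$, and (5) gives $GQ_1=\varphi(1)$. Applying (3) $n$ times therefore yields
$$(1+GQ_1)\langle f\rangle_n=\langle Y_n^2f\rangle_n+\langle Y_n^2f\rangle_{n+1}.\tag{6}$$

We extend all these maps to polynomials with coefficients in $V$.

Call $f(y_1,\dots,y_n)$ **negligible** if, for some $k<n$, the product $(1+y_{k+1})f$ is symmetric in $y_k,y_{k+1}$. Write $f\equiv g$ if $f-g$ is a sum of negligible polynomials. For negligible $f$, the expression in large parentheses in (4) is antisymmetric in $x_k,x_{k+1}$. Hence
$$f\equiv g\quad\Longrightarrow\quad\langle f\rangle_n=\langle g\rangle_n.$$
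A congruence remains valid after multiplying by $Y_n$ or adjoining the variable $y_{n+1}$.

**Lemma 2.** *Let $Z_t(x,y)=A_{t+1}(y)A_t(x)$. Then both*
$$(1+y)\,u_tZ_t(x,y)\qquad\text{and}\qquad(1+y)(1+x-xu_t)Z_t(x,y)$$
*are symmetric in $x,y$.*

*Proof.* By (1), the operator $C=(1+yu_t)Z_t(x,y)$ is symmetric. Since $u_t^2=u_t$, we have
$$(1+y)u_t=u_t(1+yu_t),\qquad 1+y=(1+y-yu_t)(1+yu_t).$$
So the two expressions equal $u_tC$ and $(1+x-xu_t)(1+y-yu_t)C$. ∎

## 4. Cancelling the non-tableaux

**Proposition 3.** *Let $\ell=\ell(\lambda)\le n$. Then*
$$y^{\lambda-1}R_{n-\ell}(y_{\ell+1},\dots,y_n)\,A(y_\ell)\cdots A(y_1)\ \equiv\sum_{\ell(\nu)=n}\ \sum_{(\delta,T)}(\delta\circ T)\,y^{\nu-1},$$
*where the inner sum is over admissible pairs of shape $\nu/\lambda$.*

*Proof.* Put $\lambda_i=0$ for $i>\ell$. For $S\subseteq[1,N]$, let $u_S$ be the product of the $u_s$ with $s\in S$, in increasing order. The left side is the sum of
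$$B[\delta(1+\min S_i)=0\text{ for }i>\ell]\;u_{S_n}\cdots u_{S_1}\prod_iy_i^{\lambda_i+|S_i|-1}$$
over tuples $(S_1,\dots,S_n)$ of subsets of $[1,N]$. The sets $S_{\ell+1},\dots,S_n$ must be nonempty, and their minima must increase by at least $2$ at each step.

Let $\alpha_i(t)=\lambda_i+\#\{s\in S_i:s\le t\}$. Call $(t,i)$ a *violation* if
$$t\in S_{i+1}\qquad\text{and}\qquad\alpha_i(t-1)\le\alpha_{i+1}(t).$$
In a shifted diagram, the $j$th box of row $i+1$ lies below the $(j+1)$st box of row $i$. So a tuple has no violation exactly when appending each $S_i$ to row $i$ of $\lambda$ gives an increasing tableau. Conversely, consecutive diagonal entries of an increasing tableau differ by at least $2$. The tuples without violations therefore give the right side.

For any other tuple, choose the violation $(t,i)$ with $t$ minimal and then $i$ maximal. We claim that
$$\alpha_{i+1}(t-1)<\alpha_i(t-2).$$
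Suppose first that $S_{i+1}$ has an element less than $t$, and let $s$ be the largest one. Since $(s,i)$ is not a violation,
$$\alpha_{i+1}(t-1)=\alpha_{i+1}(s)<\alpha_i(s-1)\le\alpha_i(t-2).$$
Otherwise $\alpha_{i+1}(t-1)=\lambda_{i+1}$. The claim then follows from $\lambda_{i+1}<\lambda_i$ if $i\le\ell$, and from $\min S_i\le t-2$ if $i>\ell$.

The claim and the violation together give
$$\alpha_{i+1}(t)\le\alpha_i(t-2)\le\alpha_i(t-1)\le\alpha_{i+1}(t).$$
So these numbers have a common value $a\ge1$, and $t-1\notin S_i$.

Now let $S_i\cap[t,N]$ and $S_{i+1}\cap[t+1,N]$ vary freely, keeping everything else fixed. This changes none of the minima $\min S_j$ with $j>\ell$. It also changes no violation $(s,j)$ with $s<t$, or with $s=t$ and $j\ge i$. Thus the tuples with violations are partitioned into classes of this form.

The letters of $S_i$ below $t$ are at most $t-2$, so they commute with $u_tA_{t+1}(y_{i+1})$. Hence the sum over one class has the form
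$$(y_iy_{i+1})^{a-1}\;v\;u_tZ_t(y_i,y_{i+1})\;H,$$
where the vector $v$ and the operator $H$ do not involve $y_i$ or $y_{i+1}$. This is negligible by Lemma 2. ∎

When $n=\ell$ there are no colour conditions, and the same proof works with any vector of $V$ in place of $B$.

## 5. The sliding identity

Fix $\varepsilon\in\{0,1\}$ and put $\bar\varepsilon=1-\varepsilon$. A symbol such as $[\varepsilon,*]$ denotes a sum of colourings with the given pattern on consecutive positions starting at $t$. The star is summed over both colours, and all other positions have fixed colours.

**Lemma 4.** *The following identities hold.*

(a) $\big((1+y)[*,\bar\varepsilon]-[*,\varepsilon]\big)u_t=[\varepsilon,*](1+yu_t)-[*,\varepsilon]$.

(b) $[*,\bar\varepsilon,\varepsilon]\,u_tu_{t+1}=[\varepsilon,*,\varepsilon]\,u_{t+1}u_t$.

*Proof.* Let $J$ be the state with the arc $(t,t+1)$. Then
$$[*,\bar\varepsilon]u_t=[\varepsilon,*]u_t=J+[\varepsilon,\bar\varepsilon],\qquad[*,\varepsilon]u_t=J+[\bar\varepsilon,\varepsilon].$$
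So both sides of (a) equal $yJ+(1+y)[\varepsilon,\bar\varepsilon]-[\bar\varepsilon,\varepsilon]$.

Both sides of (b) equal $[\varepsilon,\bar\varepsilon,\varepsilon]$ plus the state with the arc $(t,t+2)$ over a fixed point of colour $\varepsilon$. ∎

**Proposition 5.** *For $n\ge1$,*
$$Y_n^2R_n+Y_{n-1}^2R_{n-1}(y_1,\dots,y_{n-1})\ \equiv\ R_n+R_{n-1}(y_2,\dots,y_n)A(y_1).$$

*Proof.* We change the colour conditions in (2) one at a time. For $0\le k\le n$, put
$$I_k=Y_k\sum_{t_1,\dots,t_n}B\big[\delta(t_j+1)=\bar\varepsilon\ (j\le k),\ \ \delta(t_j+1)=\varepsilon\ (j>k)\big]\,O_{t_n}(y_n)\cdots O_{t_1}(y_1).$$
Thus $I_0=R_n^\varepsilon$ and $I_n=Y_nR_n^{\bar\varepsilon}$. Set $t_0=-1$ and $t_{n+1}=N+2$. These two indices carry no colour condition.

*Step 1: telescoping.* Fix $k\ge1$ and all $t_j$ with $j\ne k$. Write
$$L=O_{t_n}(y_n)\cdots O_{t_{k+1}}(y_{k+1}),\qquad H=O_{t_{k-1}}(y_{k-1})\cdots O_{t_1}(y_1),$$
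and put
$$F(p)=B[\delta(p)=\varepsilon,\ \dots]\;L\,A_p(y_k)\,H.$$
The dots stand for the conditions with $j\neq k$, which $I_k$ and $I_{k-1}$ share.

Let $t_{k-1}+2\le t\le t_{k+1}-2$. Then $u_t$ commutes with $L$, and the shared conditions do not involve positions $t$ or $t+1$. By Lemma 4(a), the term of $I_k-I_{k-1}$ with $t_k=t$ is $Y_{k-1}\big(F(t)-F(t+1)\big)$. Summing over all indices gives
$$I_k-I_{k-1}=Y_{k-1}(U_k-D_k),\qquad U_k=\sum F(t_{k-1}+2),\qquad D_k=\sum F(t_{k+1}-1).$$
The last two sums run over $(t_j)_{j\ne k}$ with $t_{k+1}-t_{k-1}\ge3$ and all other consecutive differences at least $2$. We may include the case $t_{k+1}-t_{k-1}=3$ because it contributes equally to $U_k$ and $D_k$.

*Step 2: for $1\le k<n$, we have $(1+y_k)U_{k+1}\equiv D_k$.* Write $x=y_k$ and $y=y_{k+1}$, and fix all $t_j$ with $j\ne k,k+1$. Pair the term of $U_{k+1}$ having $t_k=a$ with the term of $D_k$ having $t_{k+1}=a+1$. In both sums the range is
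$$t_{k-1}+2\le a\le t_{k+2}-3.$$

The two terms differ only in the factors involving $x,y$ and in the colours at $a,a+1,a+2$:

| term | colours | factors |
|---|---|---|
| $U_{k+1}$ | $[*,\bar\varepsilon,\varepsilon]$ | $A_{a+2}(y)\,u_a\,A_{a+1}(x)$ |
| $D_k$ | $[\varepsilon,*,\varepsilon]$ | $u_{a+1}A_{a+2}(y)\,(1+xu_a)A_{a+1}(x)$ |

The product $L'$ preceding these factors uses only letters $\ge a+3$, so it commutes with $u_a$ and $u_{a+1}$. Put
$$v=[*,\bar\varepsilon,\varepsilon]u_a,\qquad w=[\varepsilon,*,\varepsilon]u_{a+1},$$
each summed over the allowed colours at the other positions. The pair contributes
$$\big((1+x)v-w(1+xu_a)\big)\,L'\,Z_{a+1}(x,y)\,H$$
to $(1+x)U_{k+1}-D_k$.

We have $w=wu_{a+1}$, and $wu_a=vu_{a+1}$ by Lemma 4(b). So the contribution equals
$$vL'\,(1+x-xu_{a+1})Z_{a+1}(x,y)\,H\;-\;wL'\,u_{a+1}Z_{a+1}(x,y)\,H.$$
This is negligible by Lemma 2.

*Step 3: the boundary terms.* Summing Step 1 over $k$ and using Step 2 gives
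$$Y_nR_n^{\bar\varepsilon}-R_n^\varepsilon\ \equiv\ U_1-Y_{n-1}D_n.$$
Here $U_1$ carries the condition $\delta(1)=\varepsilon$, and $D_n$ carries the condition $\delta(N+1)=\varepsilon$.

For $\varepsilon=1$, both vanish in $V$. Hence
$$R_n^1\equiv Y_nR_n.\tag{7}$$
This also holds trivially for $n=0$.

For $\varepsilon=0$, both conditions hold automatically in $V$.

- The sum $U_1$ is $R_{n-1}(y_2,\dots,y_n)A(y_1)$ with the terms $t_2=1$ omitted. Those terms vanish, because $u_1$ commutes with the factors before it and joins positions $1$ and $2$.
- The sum $D_n$ is $R_{n-1}^1(y_1,\dots,y_{n-1})$ with the terms $t_{n-1}=N$ omitted. Those terms vanish, because they require $\delta(N+1)=1$.

Hence
$$Y_nR_n^1+Y_{n-1}R_{n-1}^1(y_1,\dots,y_{n-1})\ \equiv\ R_n+R_{n-1}(y_2,\dots,y_n)A(y_1).\tag{8}$$
Substituting (7) for $n$ and $n-1$ into (8) proves the proposition. ∎

## 6. A product formula for every state

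Define
$$\Phi=B\,A(x_1)A(x_2)\cdots=\sum_\gamma\Phi_\gamma\,\gamma.$$
By (1), each $\Phi_\gamma$ is a symmetric function, and $\Phi(z,x)=\Phi(x)A(z)$.

**Theorem 6.** *For every state $\gamma$ supported in $[2,N]$ and every $\lambda$,*
$$GQ_\lambda\,\Phi_\gamma=\sum_\nu\#\{\text{admissible }(\delta,T)\text{ of shape }\nu/\lambda:\ \delta\circ T=\gamma\}\;GQ_\nu.$$

*Proof.* We first show that $\Phi$ equals $\Psi=\sum_{n\ge0}\langle R_n\rangle_n$. Both have constant term $B$, and both solve the equation
$$GQ_1\cdot X=\varphi\big(X\,A(z)\big).\tag{9}$$
For $\Phi$, this is (3) with $g=1$. For $\Psi$, apply $\langle\,\cdot\,\rangle_n$ to Proposition 5, sum over $n\ge1$, and add $B$ to both sides. By (6), the result is $(1+GQ_1)\Psi=\Psi+\varphi(\Psi A(z))$.

Suppose $\Phi-\Psi$ is nonzero in $M$ variables. Let $d$ be a nonzero coordinate of its homogeneous part of lowest degree. Then $d$ is a nonconstant symmetric polynomial. Since $A(0)=1$, the lowest-degree part of (9) gives
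$$(x_1+\dots+x_M)\,d=\sum_{i=1}^Mx_i\prod_{j\ne i}\frac{x_i+x_j}{x_i-x_j}\cdot d\big|_{x_i=0}.$$
Let $e\ge1$ be the degree of $d$ in $x_1$. The left side has degree $e+1$ in $x_1$. On the right, as rational functions of $x_1$, the term $i=1$ has degree at most $1$ and every other term has degree at most $e$. This contradiction proves $\Phi=\Psi$.

Now let $\lambda'=(\lambda_2,\lambda_3,\dots)$. By (3) and (5),
$$GQ_\lambda\Phi=\varphi\big(z^{\lambda_1-1}\,(GQ_{\lambda'}\Phi)\,A(z)\big).$$
Induction on $\ell=\ell(\lambda)$, starting from $\Phi=\Psi$, gives
$$GQ_\lambda\Phi=\sum_{n\ge\ell}\big\langle y^{\lambda-1}R_{n-\ell}(y_{\ell+1},\dots,y_n)A(y_\ell)\cdots A(y_1)\big\rangle_n.$$
Apply Proposition 3 and (5), and take the coefficient of $\gamma$. ∎

## 7. Proof of Theorem A

It remains to identify the function attached to $\gamma_\mu$. In this section we work on all of $\mathbb Z$.

Let $m=\ell(\mu)$ and $r_i=m+\mu_i$. Define a tableau $T_\mu$ of shape $\mu$ recursively. Its first row is
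$$[1,r_1-1]\setminus\{r_2,\dots,r_m\},$$
and its remaining rows are those of $T_{(\mu_2,\dots,\mu_m)}$ with $2$ added to each entry. Each entry below the first row is one more than the entry above it, so $T_\mu$ is increasing.

**Proposition 7.** *The pair $(\mathbf 0,T_\mu)$ is the unique admissible pair $(\delta,T)$ of non-skew shape with $\delta\circ T=\gamma_\mu$.*

*Proof.* We use induction on $m$. The case $m=0$ follows from Lemma 1(b).

Let $m\ge1$, and let $(\delta,T)$ be such a pair. Let $S$ be the first row of $T$ and put $t=\min S$. Let $T'$ consist of the other rows, and put $\gamma'=\delta\circ T'$. The entries of $T'$ are at least $t+2$, so $\gamma'$ agrees with $\delta$ at all positions $\le t+1$.

We follow the action of $S$ on $\gamma'$. Since $S$ is read in increasing order, position $p$ is never touched after the letters $\le p$ have been read.

*The first letter.* Admissibility gives $\delta(t+1)=0$. If $\delta(t)=1$, this point of colour $1$ would survive in $\gamma_\mu$. So $\delta(t)=0$, and the letter $t$ creates an arc. Its left end remains the leftmost arc end, so $t=1$.

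*The letters $2,\dots,m$.* Suppose the right end of this new arc has reached a position $p\le m$. In $\gamma_\mu$, position $p$ is a left end. So $p\in S$, and this letter swaps the right end with a left end at $p+1$. By induction, $[1,m]\subseteq S$, and $\gamma'$ has left ends at $3,\dots,m+1$.

The number of arcs never decreases, and $\gamma_\mu$ has only $m$ arcs. Hence $\gamma'$ has no other arcs, and no further join occurs. In particular, all fixed points of $\gamma'$ have colour $0$.

*The letters greater than $m$.* These meet only right ends and fixed points. A swap of two right ends turns a crossing pair of arcs into a nested pair, and no letter reverses this. Since the arcs of $\gamma_\mu$ cross pairwise, no such swap occurs, and the arcs of $\gamma'$ also cross pairwise.

Therefore $\gamma'$ is $\gamma_{\mu'}$ translated by $2$, for a strict partition $\mu'$ with $m-1$ parts. By induction, $\delta=\mathbf 0$ and $T'$ is $T_{\mu'}$ with $2$ added to each entry.

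Put $r'_i=m+1+\mu'_i$ for $i<m$, and $r'_m=m+1$. The letters greater than $m$ carry the right end at $r'_i$ to $r_i$, by moving it rightward past fixed points. This forces
$$[r'_i,r_i-1]\subseteq S,\qquad r_i\notin S,\qquad r_{i+1}<r'_i\ \ (i<m).\tag{10}$$
Also, $S$ has no letter greater than $r_1$, since such a letter would make a join.

*The tableau condition.* Let $1\le i<m$. The second row of $T$ is $[3,r'_1-1]\setminus\{r'_2,\dots,r'_{m-1}\}$. The number of its entries less than $r'_i$ is
$$c=r'_i-3-(m-1-i)\ge1.$$
Since $T$ is increasing, $S$ has at least $c+1$ elements in $[1,r'_i-2]$. So $S$ omits at most $m-1-i$ elements of that interval. But $S$ omits the $m-i$ numbers $r_m<\dots<r_{i+1}$. Hence $r_{i+1}\ge r'_i-1$.

Together with (10), this gives $r'_i=r_{i+1}+1$. Thus $\mu'=(\mu_2,\dots,\mu_m)$, and (10) shows that $S$ is the first row of $T_\mu$. This proves uniqueness.

Conversely, the moves just described show that this row carries the translate of $\gamma_{(\mu_2,\dots,\mu_m)}$ to $\gamma_\mu$. So $\mathbf 0\circ T_\mu=\gamma_\mu$ by induction. ∎

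*Proof of Theorem A.* The action and the admissibility condition are translation invariant. So we may replace $\gamma_\mu$ by a translate $\gamma$ supported in $[2,N]$. Theorem 6 with $\lambda=\emptyset$ and Proposition 7 give
$$\Phi_\gamma=GQ_\mu.\tag{11}$$
Theorem 6 for general $\lambda$ is now Theorem A. ∎

## 8. Proofs of Theorems B and C

### The one-colour version

Repeat Sections 3–6 with two changes. Replace $x_i\oplus x_i$ by $x_i$ in $\varphi$, and replace $B$ and every $B[\,\cdots]$ by the colouring $\mathbf 0$. Then $R_n^0=R_n^1$, and the steps change as follows.

- Formula (5) gives $GP_\lambda$. Since $1+GP_1=\prod_i(1+x_i)$, formula (6) holds with $GP_1$ and $Y_n$ in place of $GQ_1$ and $Y_n^2$.
- The proof of Proposition 3 is unchanged, and only $\delta=\mathbf 0$ occurs on the right side.
- Lemma 4(a) becomes trivial. Lemma 4(b) becomes $\mathbf 0u_tu_{t+1}=\mathbf 0u_{t+1}u_t$, and both sides are the arc $(t,t+2)$.
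- Steps 1 and 2 of Proposition 5 are unchanged. The omitted boundary terms in Step 3 vanish because $\mathbf 0u_1$ and $\mathbf 0u_N$ are zero in $V$. So (8) holds.

Identity (8) and the new form of (6) give (9) directly, with $GP_1$ in place of $GQ_1$. Identity (7) is not needed. The rest of the proof of Theorem 6 is unchanged.

The unique pair in Proposition 7 has $\delta=\mathbf 0$, so (11) holds with $GP_\mu$. We conclude that
$$p^\nu_{\lambda\mu}=\#\{T\text{ increasing of shape }\nu/\lambda:\ \mathbf 0\circ T=\gamma_\mu\}.\tag{12}$$
This is a form of the known orthogonal rule [CTY, BS].

### Proof of Theorem B

The first claim is (12). Fix a tableau $T$ counted there, and put $m=\ell(\mu)$ and $k=\ell(\nu)-\ell(\lambda)$.

Exactly $m$ joins occur in computing $\mathbf 0\circ T$. Tracing the joined points back to their initial positions gives $m$ disjoint pairs of positions. A diagonal entry $t$ is preceded in the reading order only by letters $\ge t+2$, so it joins the pair $\{t,t+1\}$. There are $k$ diagonal entries, so $k\le m$.

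Choose any subset of the other $m-k$ pairs. Let $\delta$ be $1$ on the chosen pairs and $0$ elsewhere. Then $(\delta,T)$ is admissible.

In computing $\mathbf 0\circ T$, a letter meets two fixed points only when they form one of the $m$ pairs. Each pair is monochromatic in $\delta$, so the same moves occur in computing $\delta\circ T$. The surviving fixed points have colour $0$, so $\delta\circ T=\gamma_\mu$.

Each $T$ in (12) therefore contributes at least $2^{m-k}$ pairs to Theorem A. ∎

### Proof of Theorem C

We need the identity
$$v\,A(x_1)A(x_2)\cdots=\sum_P(v\circ P)\,G_{\mathrm{sh}(P)}(x)\qquad(v\in V),\tag{13}$$
where $P$ runs over increasing tableaux of ordinary partition shape. This is the theorem of Buch, Kresch, Shimozono, Tamvakis and Yong [BKSTY].

It also follows from Proposition 3. Take $\lambda=(n,n-1,\dots,1)$ and use $v$ in place of $B$. Then apply the map
$$f\longmapsto\sum_{w\in S_n}w\Big(f\prod_{i<j}\frac{1+y_j}{y_i-y_j}\Big).$$
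This map kills negligible polynomials and is linear over symmetric polynomials. By the bialternant formula [IN, §2], it sends $\prod_iy_i^{\alpha_i+n-i}$ to $G_\alpha(y_1,\dots,y_n)$. This gives (13).

Now take two alphabets $x'$ and $x$, with the letters of $x'$ first. Splitting a set-valued tableau into its letters from the two alphabets gives
$$GQ_\mu(x',x)=\sum_{\kappa\subseteq\mu}GQ_\kappa(x')\,GQ_{\mu/\!/\kappa}(x).$$
Here $\kappa$ is the set of boxes containing a letter from $x'$. The boxes containing letters from both alphabets are removable boxes of $\kappa$.

On the other hand, Theorem 6 with $\lambda=\emptyset$ and (13) give
$$\Phi(x',x)=\Phi(x')A(x_1)A(x_2)\cdots=\sum_{(\delta,T,P)}GQ_{\mathrm{sh}(T)}(x')\,G_{\mathrm{sh}(P)}(x)\;(\delta\circ T\circ P).$$
Take the coefficient of the translate of $\gamma_\mu$, use (11), and compare coefficients of the linearly independent functions $GQ_\kappa(x')$. This proves the formula for $GQ_{\mu/\!/\kappa}$. The one-colour version gives the formula for $GP_{\mu/\!/\kappa}$. ∎

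## References

- [AHHP] J. Arroyo, Z. Hamaker, G. Hawkes, J. Pan, *Type C K-Stanley symmetric functions and Kraśkiewicz–Hecke insertion*, arXiv:2503.16641.
- [Br] M. Brion, *Positivity in the Grothendieck group of complex flag varieties*, J. Algebra 258 (2002).
- [BKSTY] A. Buch, A. Kresch, M. Shimozono, H. Tamvakis, A. Yong, *Stable Grothendieck polynomials and K-theoretic factor sequences*, Math. Ann. 340 (2008).
- [BR] A. Buch, V. Ravikumar, *Pieri rules for the K-theory of cominuscule Grassmannians*, J. Reine Angew. Math. 668 (2012).
- [BS] A. Buch, M. Samuel, *K-theory of minuscule varieties*, J. Reine Angew. Math. 719 (2016).
- [BP] B. Burks, B. Pawlowski, *Reduced words for clans*, preprint (2018).
- [CTY] E. Clifford, H. Thomas, A. Yong, *K-theoretic Schubert calculus for OG(n,2n+1) and jeu de taquin for shifted increasing tableaux*, J. Reine Angew. Math. 690 (2014).
- [FG] S. Fomin, C. Greene, *Noncommutative Schur functions and their applications*, Discrete Math. 193 (1998).
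- [FK] S. Fomin, A. N. Kirillov, *Grothendieck polynomials and the Yang–Baxter equation*, Proc. FPSAC (1994).
- [HMP] Z. Hamaker, E. Marberg, B. Pawlowski, *Schur P-positivity and involution Stanley symmetric functions*, Int. Math. Res. Not. (2019).
- [IN] T. Ikeda, H. Naruse, *K-theoretic analogues of factorial Schur P- and Q-functions*, Adv. Math. 243 (2013).
- [LM] J. B. Lewis, E. Marberg, *Enriched set-valued P-partitions and shifted stable Grothendieck polynomials*, arXiv:1907.10691.
- [LM2] J. B. Lewis, E. Marberg, *Combinatorial formulas for shifted dual stable Grothendieck polynomials*, arXiv:2209.03551.
- [Ma] E. Marberg, *Classical double Grothendieck transitions*, arXiv:2512.19045.
- [PY] O. Pechenik, A. Yong, *Genomic tableaux*, arXiv:1603.08490.
- [RS] R. W. Richardson, T. A. Springer, *The Bruhat order on symmetric varieties*, Geom. Dedicata 35 (1990).
- [St] J. R. Stembridge, *Shifted tableaux and the projective representations of symmetric groups*, Adv. Math. 74 (1989).
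- [TY] H. Thomas, A. Yong, *A jeu de taquin theory for increasing tableaux, with applications to K-theoretic Schubert calculus*, Algebra Number Theory 3 (2009).
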